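\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
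\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Irreducible preimages and dense orbits]{Irreducible preimages and Zariski dense orbits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\neq\Fpb$ be an algebraically closed field of characteristic $p$. We prove that a separable polarized endomorphism of a projective variety over $K$ has a Zariski dense orbit, provided that it is defined over a finite field or that $K$ has transcendence degree at least two. The same holds for every dominant rational self-map whose topological degree is large compared with its inseparability, under a bound which is sharp. The main tool is a Bertini theorem that keeps all the iterated preimages of one curve irreducible. We also prove the dense orbit conjecture of Ghioca and Saleh for all dominant rational self-maps of surfaces defined over finite fields.
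\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Zariski dense orbit conjecture goes back to S.-W. Zhang \cite{zhang}, who predicted that a polarized endomorphism of a projective variety over a number field has an algebraic point with dense orbit. It was extended to rational self-maps in characteristic zero by E. Amerik and F. Campana \cite{AC} and by A. Medvedev and T. Scanlon \cite{MS}: the only obstruction should be an invariant rational function. Over uncountable fields this is a theorem, proved in \cite{AC} over $\mathbb C$ and by J. Bell, D. Ghioca and Z. Reichstein \cite{BGR} in any characteristic. Over a countable field, the difficulty is that the preperiodic proper subvarieties could cover all the points.

In characteristic $p$ this does happen. Every point of the plane over $\overline{\FF_p(t)}$ lies on a curve defined over a finite field, so the Frobenius map has no dense orbit. D. Ghioca and S. Saleh proposed that this accounts for all new exceptions. Let $K$ be an algebraically closed field of characteristic $p$, and write $\trdeg K$ for its transcendence degree over $\FF_p$.

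\begin{conj}[\cite{GS1}]
Assume $\trdeg K\geq 1$, and let $f\colon X\dra X$ be a dominant rational self-map of a variety over $K$. Then one of the following holds:
\begin{itemize}
\item[(A)] some point of $X(K)$ has a well-defined and Zariski dense forward orbit;
\item[(B)] there is a non-constant rational function $h$ on $X$ with $h\circ f=h$;
\item[(C)] there are an integer $m\geq1$, a variety $Y$ over a finite field $\FF_q$ with $\dim Y>\trdeg K$, and a dominant rational map $\tau\colon X\dra Y_K$ such that $\tau\circ f^m=F_q\circ\tau$, where $F_q$ is the Frobenius endomorphism of $Y$.
\end{itemize}
\end{conj}

Ghioca and Saleh treated regular self-maps of tori and of split semiabelian varieties defined over finite fields, and group endomorphisms of $\mathbb G_a^n$ defined over finite fields \cite{GS1,GS2,GS3}. J. Xie \cite{xie} treated automorphisms of projective surfaces and endomorphisms of projective varieties with large first dynamical degree. He also observed that the conjecture holds for maps defined over $\Fpb$ when $\trdeg K\geq\dim X$, where one can use the generic point of $X$.

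In this paper we obtain results in every dimension, without a group structure, over fields whose transcendence degree does not grow with the dimension. Put $n=\dim X$, and let $\lambda_i(f)$ denote the dynamical degrees of $f$ (Subsection~\ref{S:degrees}). Let $Q(f)$ be the least power of $p$ such that $u^{Q(f)}$ is separable over $f^*K(X)$ for every $u\in K(X)$. Thus $Q(f)=1$ exactly when $f$ is separable. We consider the condition
\begin{equation}\label{E:main}
\lambda_n(f)>Q(f)\,\lambda_{n-1}(f).\tag{$*$}
\end{equation}

\begin{thm}[Theorems~\ref{T:constant} and \ref{T:general}]\label{T:intro1}
Let $f\colon X\dra X$ be a dominant rational map over $K$ satisfying \eqref{E:main}. Assume either that $\trdeg K\geq 2$, or that $\trdeg K=1$ and $(X,f)$ is defined over $\Fpb$. Then every dense open subset of $X$ contains a Zariski dense forward orbit of a $K$-point.
\end{thm}

If $X$ is projective and $f$ is an endomorphism with $f^*H\equiv dH$ for an ample divisor $H$ and some $d>1$, then \eqref{E:main} reads $d>Q(f)$. So Theorem~\ref{T:intro1} gives the analogue of Zhang's conjecture for all separable polarized endomorphisms, under the stated assumption on $K$. To our knowledge this is new already for $\PP^n$. The strict inequality in \eqref{E:main} cannot be weakened: the Frobenius endomorphism of $\PP^n$ gives equality, and it has no dense orbit when $\trdeg K<n$.

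For surfaces over finite fields no numerical condition is needed.

\begin{thm}[Theorem~\ref{T:surface}]\label{T:intro2}
The conjecture holds, over every $K$, for all dominant rational self-maps of surfaces defined over $\Fpb$.
\end{thm}

We do not prove the conjecture in full. Among the maps satisfying \eqref{E:main}, one case is left open: that in which $K=\overline{\FF_p(t)}$ and the map is not defined over $\Fpb$ (see Remark~\ref{R:open}).

\medskip
Let us outline the proof of Theorem~\ref{T:intro1}, say for a separable endomorphism of $\PP^2$ over $\Fpb$ given by forms of degree $d$. A curve $C\subset\PP^2$ defines a point $x$ with coordinates in the function field of $C$. We look for a curve with two properties.

The first is that $C$ passes through a periodic point along whose cycle $f$ is \'etale. A local argument then shows that the closure $Z$ of the forward orbit of $x$ contains a point of $f^{-m}(x)$ for infinitely many $m$.

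The second is that $f^{-m}(C)$ is irreducible for every $m$. Then $Z$ contains the whole of $f^{-m}(x)$. If $Z$ lay in a curve, the push-forward of that curve by $f^m$ would have degree $O(d^m)$ and multiplicity at least $d^{2m}$ at $x$, which is impossible.

The second property consists of infinitely many conditions, so over a countable field it does not follow from the usual Bertini theorem. However, if the preimage of a smooth curve of degree $a$ splits, the Hodge index theorem gives a lower bound for the intersection of the pieces that is quadratic in $a$. The discriminant of the covering gives an upper bound that is linear in $a$. Condition \eqref{E:main} makes these bounds uniform in $m$, and so one value of $a$ works for all iterates.

Several ingredients are adapted from earlier work. Comparing self-intersection with singularities to prevent a curve from splitting in a covering is an idea familiar from Nori's work on Zariski's conjecture \cite{nori}. Lemma~\ref{L:height} is a geometric form of the inequality of Mahler and Silverman \cite{silverman}. The use of a periodic point over a finite field to control an orbit follows Amerik \cite{amerik}. The last step in the proof of Theorem~\ref{T:intro2} is modeled on Cantat's argument for invariant hypersurfaces \cite{cantat}.

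\subsection*{Structure of the paper}
Section~\ref{Sec:bertini} proves a Bertini theorem for towers of coverings and involves no dynamics. In Section~\ref{Sec:tower} we apply it to the iterated preimages of a rational map. Theorems~\ref{T:intro1} and \ref{T:intro2} are proved in Sections~\ref{Sec:dense} and \ref{Sec:surface}, respectively.

\subsection*{Notation}
We put $k=\Fpb$. Varieties are geometrically integral, and $X$ always has dimension $n\geq 1$. Subscripts such as $X_E$ denote base change. A finite morphism is \emph{\'etale over} a point of its target if it is \'etale at every point above it; this is an open condition. A set of $E$-rational points that is dense in $X_E$ remains dense after any extension of $E$.

\section{A Bertini Theorem for Towers of Coverings}\label{Sec:bertini}

\subsection{Normalized discriminants}
Let $V\subseteq\PP^n_k$ be a smooth closed subvariety of dimension $e\geq1$. We write $H$ for the hyperplane class and for its pullbacks. The degree of a Weil divisor $G$ on a variety finite and surjective over $V$ is $\deg G=G\cdot H^{e-1}$.

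Let $M/k(V)$ be a separable extension of degree $r$. Let $\pi\colon Y\to V$ be the normalization of $V$ in $M$, and $\Delta$ its discriminant divisor on $V$. We put
\[
\delta(M/V)=\frac{\deg\Delta}{r\deg V}.
\]

\begin{prop}\label{P:split}
Assume $e\geq2$. Let $W\in|aH|$ be a smooth irreducible divisor on $V$ such that $\pi$ is \'etale over its generic point.
\begin{itemize}
\item[(1)] Write $\pi^*W=A+B$ with $A$ and $B$ non-zero effective Weil divisors, and let $\alpha r$ be the degree of $A\to W$. Then
\[
\alpha(1-\alpha)\leq\frac{\delta(M/V)}{2a}.
\]
\item[(2)] If $\pi^{-1}(W)$ is irreducible, with function field $M_W$, then $\delta(M_W/W)\leq\delta(M/V)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\xi$ be a point of codimension one of $W$, and put $R=\cO_{W,\xi}$. A normal ring of dimension two is Cohen--Macaulay, so $(\pi_*\cO_Y)_\xi$ is free over the regular ring $\cO_{V,\xi}$. Hence $\Lambda=(\pi_*\cO_Y)_\xi\otimes R$ is an $R$-order in an \'etale $k(W)$-algebra, and its discriminant is a local equation of $\Delta|_W$. If $\wt\Lambda$ is the maximal order, then
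\begin{equation}\label{E:index}
\ord_\xi(\Delta|_W)=\ord_\xi\disc(\wt\Lambda)+2\len_R(\wt\Lambda/\Lambda).
\end{equation}
Since $\deg(\Delta|_W)=a\deg\Delta$ and $\deg W=a\deg V$, this gives (2).

For (1), note that $A$ and $B$ are reduced and have no common component. Let $I_A$ be the ideal sheaf of $A$, and $\rho\colon Y'\to Y$ its blow-up. Write $I_A\cO_{Y'}=\cO_{Y'}(-A')$ and $\rho^*\pi^*W=A'+B'$. Then $A'$ and $B'$ are effective Cartier divisors. On $Y'$ we have $H^e=r\deg V$ and $A'\cdot H^{e-1}=\alpha ar\deg V$. The Hodge index inequality $(A'^2\cdot H^{e-2})(H^e)\leq(A'\cdot H^{e-1})^2$ for the nef class $H$ gives
\begin{equation}\label{E:lower}
A'\cdot B'\cdot H^{e-2}=a\,A'\cdot H^{e-1}-A'^2\cdot H^{e-2}\geq\alpha(1-\alpha)a^2r\deg V.
\end{equation}

We now bound the same number from above. As a cycle, $B'$ is the sum of the strict transform $\widehat B$ of $B$ and an effective $\rho$-exceptional cycle. Since $-A'$ is $\rho$-ample, each exceptional component $G$ satisfies $A'\cdot G\cdot H^{e-2}\leq0$. So it suffices to bound $A'\cdot\widehat B\cdot H^{e-2}$.

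Decompose $\wt\Lambda=\wt\Lambda_A\times\wt\Lambda_B$. The image of $I_A$ in $\Lambda$ is $I=\Lambda\cap(0\times\wt\Lambda_B)$. Therefore the push-forward of $A'\cdot\widehat B$ to $W$ has coefficient at $\xi$ equal to
\[
\len_R(\wt\Lambda_B/I\wt\Lambda_B)\leq\len_R(\wt\Lambda_B/I)\leq\len_R(\wt\Lambda/\Lambda).
\]
By \eqref{E:index}, we obtain
\[
A'\cdot B'\cdot H^{e-2}\leq\tfrac12\deg(\Delta|_W)=\tfrac12\,a\,r\,\delta(M/V)\deg V.
\]
Comparing this with \eqref{E:lower} proves (1).
\end{proof}

\begin{theorem}\label{T:bertini}
Let $k(V)=M_0\subseteq M_1\subseteq\cdots$ be finite separable extensions, let $V_m$ be the normalization of $V$ in $M_m$, and let $P\in V(k)$. Assume that there are constants $N$ and $c$ such that, for all $m\geq0$:
\begin{itemize}
\item[(a)] $[M_{m+1}:M_m]\leq N$;
\item[(b)] $\delta(M_m/V)\leq c$;
\item[(c)] $V_{m+1}\to V_m$ is \'etale over some point $P_m\in V_m$ lying above $P$.
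\end{itemize}
Then there is an irreducible curve in $V$ through $P$, with generic point $\eta$, such that every $V_m\to V$ is \'etale over $\eta$ and has exactly one point above $\eta$.
\end{theorem}

\begin{proof}
We begin with an observation. Suppose that $\zeta\in V$ specializes to $P$ and has exactly one point $\zeta_j\in V_j$ above it for each $j\leq m$. By going-down, $\zeta_j$ specializes to $P_j$, so $V_{j+1}\to V_j$ is \'etale over $\zeta_j$. Hence $V_{m+1}\to V$ is \'etale over $\zeta$.

We argue by induction on $e$. If $e=1$, take $V$ itself. If $e\geq2$, fix an integer $a>\max(Nc,1)$. By Bertini's theorem, there is a smooth irreducible $W\in|aH|$ through $P$. We claim that its preimage $W_m$ in $V_m$ is irreducible for all $m$.

Suppose this holds up to level $m$. By the observation, $V_{m+1}\to V$ is \'etale over the generic point of $W$. If $W_{m+1}$ is reducible, one of its components has degree $i$ over $W_m$, where $0<i<N_m:=[M_{m+1}:M_m]$. Apply Proposition~\ref{P:split}(1) to $M_{m+1}$ with $\alpha=i/N_m$. We get
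\[
\frac1{2N}\leq\frac{N_m-1}{N_m^2}\leq\alpha(1-\alpha)\leq\frac{c}{2a},
\]
contrary to the choice of $a$. This proves the claim.

The function fields of the $W_m$ form a tower of separable extensions of $k(W)$ satisfying (a). It satisfies (b) by Proposition~\ref{P:split}(2). It also satisfies (c): take any point above $P_m$ on the normalization of $W_m$, and use that normalization commutes with \'etale base change. The induction hypothesis gives a curve in $W$ through $P$ whose generic point $\eta$ has exactly one point above it in the normalization of each $W_m$, hence in each $V_m$. The observation shows that each $V_m\to V$ is \'etale over $\eta$.
\end{proof}

\subsection{Heights}
We will verify condition (b) by means of heights. Take $V=\PP^n$. For $\theta$ in a finite extension $M$ of $k(\PP^n)$, not necessarily separable, put
\[
\mathrm{ht}(\theta)=\frac1{[M:k(\PP^n)]}\sum_v\max(0,-v(\theta))\deg v,
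\]
where $v$ runs over the prime divisors of the normalization of $\PP^n$ in $M$. This does not depend on $M$, and $\mathrm{ht}(\theta^j)=j\,\mathrm{ht}(\theta)$ for $j\geq1$.

\begin{lemma}\label{L:height}
Let $M/k(\PP^n)$ be finite and separable, and let $\theta$ be separable of degree $N$ over $M$. Then
\[
\delta(M(\theta)/\PP^n)\leq\delta(M/\PP^n)+(2N-2)\,\mathrm{ht}(\theta).
\]
\end{lemma}

\begin{proof}
Let $g\in M[T]$ be the monic minimal polynomial of $\theta$. For a prime divisor $v$ as above, let $v(g)\leq0$ be the least valuation of a coefficient of $g$, and let $g_v$ be a scalar multiple of $g$ that is primitive at $v$. Since $k$ is infinite, $g_v(b)$ is a unit at $v$ for some $b\in k$. Then $1/(\theta-b)$ is integral at $v$, and its discriminant is $\disc(g_v)$ up to a unit. So the relative discriminant of $M(\theta)/M$ has order at most
\[
v(\disc g_v)=v(\disc g)-(2N-2)\,v(g)
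\]
at $v$. Multiply by $\deg v$ and sum. The first term contributes zero, since a principal divisor has degree zero. By Gauss's lemma, $-\sum_v v(g)\deg v=[M(\theta):k(\PP^n)]\,\mathrm{ht}(\theta)$. The lemma now follows from the formula for discriminants in a tower.
\end{proof}

\section{The Tower of Iterated Preimages}\label{Sec:tower}

\subsection{Dynamical degrees}\label{S:degrees}
Let $X$ be a normal projective variety over an algebraically closed field, $H$ an ample divisor, and $f\colon X\dra X$ a dominant rational map. Let $\Gamma_m$ be the normalized graph of $f^m$, with projections $\mathrm{pr}_1$ to the source and $\mathrm{pr}_2$ to the target. One sets
\[
\deg_i(f^m)=(\mathrm{pr}_2^*H)^i\cdot(\mathrm{pr}_1^*H)^{n-i},\qquad \lambda_i(f)=\lim_{m\to\infty}\deg_i(f^m)^{1/m}.
\]
In any characteristic, the limit exists and depends neither on $H$ nor on the birational model \cite{dang,truong}. We write $D=\lambda_n(f)$, which is the degree of the field extension defined by $f$, and $Q=Q(f)$. Condition \eqref{E:main} implies
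\begin{equation}\label{E:sum}
\sum_{m\geq0}\frac{Q^m\deg_{n-1}(f^m)}{D^m}<\infty.
\end{equation}
For the rest of this section, $X$ and $f$ are defined over $k$.

\subsection{Adapted open sets}\label{S:adapted}
Choose $\theta\in k(X)$ such that $(f^*k(X))(\theta)$ is the separable closure of $f^*k(X)$ in $k(X)$, and let $N$ be its degree. Normalizing the target of $f$ in this field and in $k(X)$, we get finite morphisms
\[
X''\longrightarrow X'\longrightarrow X.
\]
The first is a universal homeomorphism, the second is separable of degree $N$, and $X''$ is birational to the source of $f$.

We call a dense open subset $U\subseteq X$ \emph{adapted} if it is smooth, the birational map $X\dra X''$ is an open immersion on $U$, and $X'\to X$ is \'etale over $U$. Every sufficiently small dense open subset is adapted. For such a $U$, let $U_m$ be the open set of points $y$ with $y,f(y),\dots,f^m(y)\in U$. Then $f^m\colon U_m\to U$ is a quasi-finite morphism.

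\begin{lemma}\label{L:periodic}
Every adapted open set $U$ contains the whole orbit of a periodic point $P\in X(k)$.
\end{lemma}

\begin{proof}
Suppose that $X$, $U$ and $f$ are defined over $\FF_q$. By a theorem of Hrushovski \cite{hrushovski}, reproved by Varshavsky \cite{varshavsky}, an irreducible subvariety of $U\times U$ that dominates both factors meets the graph of $F_q^a$ for all large $a$. So there is a point $P\in U(k)$ with $f(P)=F_q^a(P)$. Then $f^j(P)=F_q^{aj}(P)\in U$ for all $j$, and $P$ is periodic.
\end{proof}

\begin{lemma}\label{L:recurrent}
Let $U$ be adapted, and let $P$ be a point of period $r$ with orbit in $U$. Let $C\subseteq X$ be an irreducible curve through $P$. Put $E=k(C)$, and let $x\in X(E)$ be the tautological point. Then the forward orbit of $x$ lies in $U$. Moreover, let $Z\subseteq X_E$ be the closure of $\{f^j(x):j\geq1\}$. For every multiple $m\geq0$ of $r$, there is a point $x_m\in Z\cap(U_m)_E$ with $f^m(x_m)=x$.
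\end{lemma}

\begin{proof}
Each $U_m$ contains $P$, hence the generic point of $C$. This gives the first assertion.

Let $\wt C$ be the normalization of $C$ and $\wt P$ a point above $P$. Let $T$ be the spectrum of the completed local ring of $X\times\wt C$ at $(P,\wt P)$, with its natural map $\iota\colon T\to X\times\wt C$. The image of $\iota$ lies in every $U_m\times\wt C$. Near each point of the cycle of $P$, the map $f$ is a finite universal homeomorphism followed by an \'etale map. Hence $f^r\times\mathrm{id}$ induces a homeomorphism $g\colon T\to T$.

Let $\gamma\in T$ be the generic point of the germ of the graph of $\wt C\to X$. Viewing $X_E$ inside $X\times\wt C$, we have $\iota(g^i\gamma)=f^{ri}(x)$ for $i\geq0$. For $j\in\mathbb Z$, let $T_j$ be the closure of $\{g^i\gamma:i\geq j\}$. Since $T$ is noetherian, $T_j=T_{j+1}$ for large $j$. Since $g(T_j)=T_{j+1}$ and $g$ is bijective, the same equality holds for all $j$. In particular $g^{-m/r}\gamma\in T_1$, and we may take $x_m=\iota(g^{-m/r}\gamma)$.
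\end{proof}

\subsection{The tower}\label{S:tower}
For $m\geq0$, let $L_m$ be a copy of $k(X)$, and embed $L_m$ in $L_{m+1}$ by $f^*$. Let $\theta_m\in L_m$ be the copy of $\theta$, and let $S_m$ be the separable closure of $L_0$ in $L_m$. Thus $[L_m:L_0]=D^m$ and $[S_m:L_0]=N^m$. We have
\begin{equation}\label{E:fields}
L_m^{Q^m}\subseteq S_m\qquad\text{and}\qquad S_{m+1}=S_m\big(\theta_{m+1}^{Q^m}\big).
\end{equation}
Indeed, assume the first inclusion for $m$. Then $\theta_{m+1}^{Q^m}$ is separable over $S_m$. Raising the inclusion $L_{m+1}^Q\subseteq L_m(\theta_{m+1})$ to the power $Q^m$ gives $L_{m+1}^{Q^{m+1}}\subseteq S_m(\theta_{m+1}^{Q^m})$. This proves the equality for $m$ and the inclusion for $m+1$.

Let $Y_m$ and $\wt Y_m$ be the normalizations of $X$ in $S_m$ and $L_m$. The map $\wt Y_m\to Y_m$ is a universal homeomorphism. By Zariski's main theorem, $U_m$ is an open subset of $\wt Y_m$, on which the projection to $X$ is $f^m$.

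Since $U_m\subseteq U$, the extension $L_m(\theta_{m+1})=L_mS_{m+1}$ of $L_m$ is unramified over $U_m$. By the topological invariance of finite \'etale coverings, $Y_{m+1}\to Y_m$ is therefore \'etale over the image of $U_m$.

\begin{theorem}\label{T:irreducible}
Assume \eqref{E:main}, and let $\varphi\colon X\to\PP^n$ be a finite separable morphism. Let $U$ be an adapted open set such that $\varphi$ is \'etale over $\varphi(U)$, and let $P$ be a periodic point with orbit in $U$. Then there is an irreducible curve $C\subseteq X$ through $P$, with generic point $\eta$, such that for every $m$:
\begin{itemize}
\item[(1)] $Y_m\to X$ is \'etale over $\eta$;
\item[(2)] $\wt Y_m$ has exactly one point above $\eta$.
\end{itemize}
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem~\ref{T:bertini} for the point $\varphi(P)$ and the tower
\[
k(\PP^n)\subseteq S_0\subseteq S_1\subseteq\cdots.
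\]
Condition (a) is clear. Condition (c) holds at the first step by the choice of $U$. It holds at the later steps by Subsection~\ref{S:tower}, because $U_m$ contains the point of the cycle of $P$ that $f^m$ sends to $P$.

For (b), take $H=\varphi^*\cO(1)$, and write $\theta=s/s'$ with $s,s'\in H^0(X,bH)$. The polar divisor of $\theta_m$ on $\wt Y_m$ is bounded by the push-forward of $\mathrm{pr}_1^*\dv(s')$ under the birational morphism $\Gamma_m\to\wt Y_m$. Hence
\[
\mathrm{ht}(\theta_m)\leq b\,\frac{\deg_{n-1}(f^m)}{D^m}.
\]
By \eqref{E:fields} and Lemma~\ref{L:height},
\[
\delta(S_m/\PP^n)\leq\delta(S_0/\PP^n)+(2N-2)\,b\sum_{j=1}^{m}\frac{Q^{j-1}\deg_{n-1}(f^j)}{D^j}.
\]
This is bounded independently of $m$, by \eqref{E:sum}.

Theorem~\ref{T:bertini} now gives a curve in $\PP^n$ through $\varphi(P)$. Its preimage $C$ in $X$ has the required properties.
\end{proof}

\section{Existence of Dense Orbits}\label{Sec:dense}

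The conclusion of Theorem~\ref{T:intro1} concerns all dense open subsets of $X$. It is therefore birationally invariant, and we are free to choose the model and to shrink the open set.

\begin{theorem}\label{T:constant}
Let $f\colon X\dra X$ be a dominant rational map over $k$ satisfying \eqref{E:main}. Let $K\supsetneq k$ be algebraically closed. Then every dense open subset of $X_K$ contains a Zariski dense forward orbit of a $K$-point.
\end{theorem}

\begin{proof}
Using a separating transcendence basis of $k(X)$, we may assume that $X$ is normal and has a finite separable morphism $\varphi$ to $\PP^n$.

We first treat an open set of the form $U_K$, with $U$ open in $X$. Shrink $U$ so that it is as in Theorem~\ref{T:irreducible}. Choose $P$, of period $r$, by Lemma~\ref{L:periodic}, and then $C$ by Theorem~\ref{T:irreducible}. Let $E$, $x$ and $Z$ be as in Lemma~\ref{L:recurrent}. Since $E$ embeds in $K$ over $k$, it suffices to prove that $Z=X_E$.

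Suppose not. Let $H$ be very ample on $X$, and choose a non-zero $w\in H^0(X_E,bH)$ vanishing on $Z$. For a positive multiple $m$ of $r$, consider the effective divisor
\[
G_m=\mathrm{pr}_{2*}\mathrm{pr}_1^*\dv(w)
\]
on $X_E$, formed using $\Gamma_m$. The multiplicity of an effective divisor at a smooth rational point is at most its degree, so
\begin{equation}\label{E:upper}
\mult_xG_m\leq G_m\cdot H^{n-1}=b\deg_{n-1}(f^m).
\end{equation}

The fibre of $(\wt Y_m)_E\to X_E$ over $x$ is the fibre of $\wt Y_m\to X$ over $\eta$. It thus consists of a single point, which must be the point $x_m\in Z\cap(U_m)_E$ of Lemma~\ref{L:recurrent}. Let
\[
A\subseteq B\subseteq\wt B
\]
be the local rings of $X_E$, $(Y_m)_E$ and $(\wt Y_m)_E$ at $x$ and at the points above it. These are finite extensions of normal domains, of degrees $N^m$ and $(D/N)^m$, and $B$ is \'etale over the regular ring $A$.

After trivializing $H$ near $x_m$, we may regard $w$ as an element of the maximal ideal of $\wt B$. The map $\Gamma_m\to\wt Y_m$ is an isomorphism over $U_m$, so $\Nm_{\wt B/A}(w)$ is a local equation of $G_m$ at $x$. By \eqref{E:fields} and normality, $u=w^{Q^m}$ belongs to $B$. It lies in the maximal ideal of $B$, which is $\mathfrak m_AB$. As $B$ is free of rank $N^m$ over $A$, it follows that $\Nm_{B/A}(u)\in\mathfrak m_A^{N^m}$. Therefore
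\[
\Nm_{\wt B/A}(w)^{Q^m}=\Nm_{B/A}(u)^{(D/N)^m}\in\mathfrak m_A^{D^m},
\]
and $\mult_xG_m\geq(D/Q)^m$. For large $m$, this and \eqref{E:upper} contradict \eqref{E:main}. Hence $Z=X_E$.

Finally, let $O$ be any dense open subset of $X_K$. It contains the locus in an affine open set $U_K$ where some function $\sum_{i=1}^l a_i\otimes u_i$ is non-zero. Here the $a_i\in K$ are linearly independent over $k$, and the $u_i\in\cO(U)$ are non-zero. Shrink $U$ so that $u_1$ is a unit, and construct $x\in U(E)$ as above. The orbit of $x$ lies in $O$ as soon as $E$ is embedded in $K$ in such a way that the $a_i$ remain linearly independent over its image.

To find such an embedding, start from any $k$-embedding $E\subset K$, and put $F=E(a_1,\dots,a_l)$. The decreasing fields $F^{p^j}$ have intersection $k$. So the $a_i$ are linearly independent over $F^{p^j}$ for large $j$; otherwise a minimal dependence relation, normalized to have one coefficient equal to $1$, would eventually be independent of $j$ and have coefficients in $k$. Since $C$ is defined over a finite field, $E^{p^j}$ is $k$-isomorphic to $E$ for infinitely many $j$. Such an isomorphism, for large $j$, is the desired embedding.
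\end{proof}

\begin{theorem}\label{T:general}
Let $K$ be algebraically closed with $\trdeg K\geq2$, and let $f\colon X\dra X$ be a dominant rational map over $K$ satisfying \eqref{E:main}. Then every dense open subset $O\subseteq X$ contains a Zariski dense forward orbit of a $K$-point.
\end{theorem}

\begin{proof}
We may assume that $X$ is normal and projective, with a very ample divisor $H$. Over a small affine open subset of the target, $f$ factors as in Subsection~\ref{S:adapted} into a finite flat purely inseparable map and a finite \'etale map. Spreading out, we find a smooth finitely generated $k$-algebra $R\subset K$ of dimension at least two, together with the following data:
\begin{itemize}
\item a flat projective model $(\cX,H)$ over $R$ with geometrically integral and normal fibres;
\item affine open subsets $\cU,\mathcal V\subset\cX$, smooth over $R$ with non-empty fibres, such that $\cU_K\subseteq O$;
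\item a model $\cU\to\cU'\to\mathcal V$ of $f$ of degree $D$, in which both maps are finite, flat and surjective, the second is \'etale, and $\cO(\cU)^Q\subseteq\cO(\cU')$.
\end{itemize}

Fix a closed point $s$ of $\Spec R$, and let $v$ be the discrete valuation of $\mathrm{Frac}(R)$ given by the order of vanishing at $s$. Its residue field is transcendental over $k$, because $\dim R\geq2$.

The fibre $f_s\colon\cX_s\dra\cX_s$ is a dominant map over $k$ of degree $D$, and $Q(f_s)\leq Q$. Over the valuation ring of $v$, the closure of the graph of $f^m$ is flat, and its special fibre has the base change of the graph of $f_s^m$ as a component. Both pullbacks of $H$ are nef, so $\deg_{n-1}(f_s^m)\leq\deg_{n-1}(f^m)$. Thus $f_s$ satisfies \eqref{E:main}.

Extend $v$ to a valuation of $K$. Its ring $\cO_K$ is henselian, and its residue field $\kappa\supsetneq k$ is algebraically closed. By Theorem~\ref{T:constant}, there is a point $\bar x\in\cU_s(\kappa)$ whose orbit stays in $\cU_s$ and is dense in $(\cX_s)_\kappa$. By smoothness, $\bar x$ lifts to a point $x\in\cU(\cO_K)$. The orbit of $x$ stays in $\cU(\cO_K)$ and reduces to the orbit of $\bar x$.

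Suppose that a non-zero $w\in H^0(X,bH)$ vanishes on the orbit of $x$. We may take $b$ so large that $H^0(\cX,bH)$ is a projective $R$-module whose formation commutes with base change. After scaling, $w$ is defined over $\cO_K$ and has non-zero reduction. That reduction vanishes on the orbit of $\bar x$, a contradiction.
\end{proof}

\begin{cor}
Let $f$ be a surjective endomorphism of a projective variety $X$ over $K$. Assume that $\trdeg K\geq2$, or that $\trdeg K=1$ and $(X,f)$ is defined over $k$. If $f^*H-Q(f)H$ is ample for some ample divisor $H$, then $f$ has a Zariski dense orbit in $X(K)$. In particular, this holds if $f$ is separable and polarized.
\end{cor}

\begin{proof}
We may replace $X$ by its normalization. There is a real number $t>Q$ such that $f^*H-tH$ is nef. Then $f^{m*}H-t^mH$ is nef for all $m$, and so
\[
t^m\deg_{n-1}(f^m)\leq(f^{m*}H)^n=D^mH^n.
\]
Hence $D\geq t\lambda_{n-1}(f)>Q\lambda_{n-1}(f)$, and Theorem~\ref{T:constant} or \ref{T:general} applies.
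\end{proof}

\begin{remark}\label{R:open}
When $K=\overline{\FF_p(t)}$, every non-trivial valuation of $K$ has residue field $k$, so the proof of Theorem~\ref{T:general} does not apply. One could instead spread out $f$ to a self-map of a variety of dimension $n+1$ over $k$. That map preserves the function $t$, so it cannot satisfy \eqref{E:main}. This is why the maps over $\overline{\FF_p(t)}$ that are not defined over $k$ remain outside our results.
\end{remark}

\section{The Case of Surfaces}\label{Sec:surface}

We now drop condition \eqref{E:main}. The following lemma is the standard reason why the generic point has dense orbit in the absence of invariant functions (cf.\ \cite{BGR,xie}).

\begin{lemma}\label{L:generic}
Let $f\colon X\dra X$ be a dominant rational map over $k$ with no non-constant invariant rational function, and put $\sigma=f^*$. If $u_1,\dots,u_l\in k(X)$ are linearly independent over $k$, then the $l$ sequences $(\sigma^ju_i)_{j\geq0}$ are linearly independent over every extension of $k(X)$.
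\end{lemma}

\begin{proof}
It suffices to prove independence over $k(X)$. The vectors $a\in k(X)^l$ such that $\sum_ia_i\sigma^ju_i=0$ for all large $j$ form a $\sigma$-stable subspace. If it is non-zero, choose in it a non-zero vector $a$ of minimal support, with one coordinate equal to $1$. Then $\sigma a-a$ has smaller support, so $\sigma a=a$ and $a\in k^l$. But then $\sigma^j(\sum_ia_iu_i)=0$ for large $j$, a contradiction.
\end{proof}

\begin{theorem}\label{T:surface}
Let $f$ be a dominant rational self-map of a surface $X$ over $k$, and let $K\supsetneq k$ be algebraically closed. Then one of \textup{(A)}, \textup{(B)} and \textup{(C)} holds for $f$ over $K$.
\end{theorem}

\begin{proof}
We may take $X$ smooth and projective. Assume that (B) fails. Then no iterate of $f$ has a non-constant invariant function either, as one sees by taking elementary symmetric functions over its orbit.

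If $\trdeg K\geq2$, an embedding of $k(X)$ in $K$ gives a point whose orbit is dense by Lemma~\ref{L:generic}. So assume that $\trdeg K=1$ and that (A) fails. We prove (C) in three steps.

Choose an adapted open set $U$ on which $X$ agrees with the given model. By Lemma~\ref{L:periodic}, applied to a smaller open set, there is a periodic point $P$ with orbit in $U$ such that all $N$ points of $X''$ above $f(P)$ lie in $U$.

\smallskip
\emph{Step 1: every irreducible curve $C$ through $P$ is periodic.} Let $E$, $x$ and $Z$ be as in Lemma~\ref{L:recurrent}. Since $E$ embeds in $K$ and (A) fails, $Z\neq X_E$. On an affine open set, $Z$ is then contained in the zero locus of a non-zero function $\sum_ia_i\otimes u_i$, with $a_i\in E$ and with $u_i\in k(X)$ linearly independent over $k$.

Suppose that a point $z\in Z$ lies above the generic point of $X$. Then all the points $f^j(z)$ lie in $Z$, so $\sum_ia_i\sigma^ju_i=0$ in the residue field of $z$ for all $j\geq0$. This contradicts Lemma~\ref{L:generic}. Hence $Z$ projects into a proper closed subset of $X$, and there are only finitely many distinct curves $f^j(C)$ with $j\geq1$. Lemma~\ref{L:recurrent} with $m=0$ gives $x\in Z$, so $C$ is one of them.

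\smallskip
\emph{Step 2: $f$ is purely inseparable.} If $N\geq2$, there is a point $P'\neq P$ in $U$ with $f(P')=f(P)$. Choose a smooth irreducible projective curve $C\subset X$ of genus at least two through $P$ and $P'$. By Step 1, some $f^m$ with $m\geq1$ induces a non-constant self-map of $C$. By the Riemann--Hurwitz formula, this self-map is purely inseparable, hence injective. But $f^m$ is defined at $P$ and $P'$ and takes the same value at both. So $N=1$.

\smallskip
\emph{Step 3: construction of the Frobenius factor.} Replacing $f$ by an iterate and shrinking $U$ around $P$, we may assume that $f(P)=P$, that $f$ is injective on $U$, and that $D=q^2$ with $q$ a power of $p$.

By Step 1, $f$ permutes the irreducible curves through $P$. For such a curve $C$, we have $f^*(f(C))=e(C)\,C$ on $U$, with $e(C)$ a positive integer. The map induced by $f$ on $\widehat\cO_{X,P}$ is finite and flat of degree $q^2$. Hence, for distinct curves $C$ and $C'$ through $P$,
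\[
e(C)\,e(C')\,(C\cdot C')_P=q^2\,(f(C)\cdot f(C'))_P.
\]
Put $e_m(C)=\prod_{0\leq j<m}e(f^j(C))$. If $m$ is a common period of $C$ and $C'$, we get $e_m(C)e_m(C')=q^{2m}$. Applying this to the pairs among three distinct curves, we conclude that $e_m(C)=q^m$ whenever $f^m(C)=C$.

Let $(C_j)_{j\in\mathbb Z/m}$ be a cycle of curves through $P$, with $f(C_j)=C_{j+1}$. Since $e_m(C_0)=q^m$, there are positive integers $b_j$ with $b_{j+1}e(C_j)=qb_j$ for all $j$. The divisor $G=\sum_jb_jC_j$ attached to the cycle then satisfies $f^*G=qG$ on $U$.

Now take any infinite set $\Sigma$ of such cycles. Consider the group of $h\in k(X)^\times/k^\times$ whose divisor is an integral combination of the divisors attached to $\Sigma$. It has infinite rank, because $\Pic(X)\otimes\mathbb Q$ is finite-dimensional when the ground field is $\Fpb$. The homomorphism $h\mapsto f^*h/h^q$ sends it to the finitely generated group $\cO(U)^\times/k^\times$. So there is a non-constant $h$, with divisor supported on the cycles in $\Sigma$, such that $f^*h=ch^q$ for some $c\in k^\times$. As $c$ is a root of unity, we may replace $h$ by a power and assume that $f^*h=h^q$. Since (B) fails, $q>1$.

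Call a curve \emph{horizontal} if $h$ restricts to a non-constant rational function on it. There are infinitely many horizontal curves through $P$, and $f$ permutes them. Repeating the construction with the cycles of horizontal curves, we get a non-constant $h'$ with $f^*h'=h'^q$ whose divisor has only horizontal components. The valuation of a horizontal curve is trivial on $k(h)$, hence on every non-zero element algebraic over $k(h)$. It follows that $h$ and $h'$ are algebraically independent.

Thus $\tau=(h,h')\colon X\dra\mathbb A^2$ is dominant and satisfies $\tau\circ f=F_q\circ\tau$. Since $2>\trdeg K$, this is (C).
\end{proof}

\end{document}
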